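\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sha}{\lfloor 3\Delta/2\rfloor}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\emphd}[1]{\textbf{\textit{#1}}}

\title{Optimal Edge-Coloring Algorithms for Multigraphs of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Shannon, $\Sha$ colors suffice to properly color the edges of a multigraph of maximum degree $\Delta$. For multigraphs with $n$ vertices and $m$ edges, we show that such a coloring can be computed deterministically in $O(n+m)$ time, and in the \LOCAL{} model in $O(\log n)$ deterministic or $O(\log\log n)$ randomized rounds. No bound on $\Delta$ is assumed, and the implied constants do not depend on it. As functions of the input size, all three running times are optimal. The best previous sequential algorithm was randomized and took $O(m\log\Delta)$ time, and the previous distributed algorithms had a polynomial dependence on $\Delta$. More generally, for each fixed $\eps>0$ and all large $\Delta$, we obtain the same running times with only $\max\{\chi'(G),(1+\eps)\Delta\}$ colors.
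\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, $G$ is a finite loopless multigraph with $n$ vertices and $m$ edges. We write $[r]=\{1,\ldots,r\}$. The degree of a vertex $v$ is $\deg_G(v)$, the maximum degree is $\Delta(G)$, and the number of edges between $x$ and $y$ is their multiplicity $\mu(x,y)$. For disjoint vertex sets $S$ and $T$, we let $e(S)$ count the edges inside $S$ and $e(S,T)$ the edges between $S$ and $T$. A \emphd{proper $r$-edge-coloring} gives each edge a color from $[r]$ so that edges with a common endpoint get different colors. The least $r$ for which one exists is the \emphd{chromatic index} $\chi'(G)$.

Every color class is a matching, so $\chi'(G)$ is at least $\Delta(G)$ and at least the \emphd{density}
\[\Gamma(G)=\max\left\{\frac{2e(S)}{|S|-1}\,:\,S\subseteq V(G),\ |S|\geq 3\text{ odd}\right\}.\]
We shall use two upper bounds. The first is attained by a triangle with nearly equal multiplicities. The second was conjectured by Goldberg and Seymour.

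\begin{theorem}[Shannon \cite{Sha}]\label{thm:sha}
If $G$ has maximum degree $\Delta$, then $\chi'(G)\leq\Sha$.
\end{theorem}

\begin{theorem}[Chen, Jing and Zang \cite{CJZ}; see also \cite{Jing}]\label{thm:gs}
Every multigraph $G$ satisfies $\chi'(G)\leq\max\{\Delta(G)+1,\lceil\Gamma(G)\rceil\}$.
\end{theorem}

Our subject is the time needed to find the coloring promised by Theorem~\ref{thm:sha}. Shannon's proof takes $O(m(n+\Delta))$ time. Dhawan \cite{Dha} improved this for bounded $\Delta$, giving a deterministic $O(\Delta^8n\log n)$ time algorithm and a randomized $O(\Delta^{18}n)$ time algorithm. Assadi, Behnezhad, Bhattacharya, Costa, Solomon and Zhang \cite{ABBCSZ} then gave a randomized $O(m\log\Delta)$ time algorithm for all $\Delta$. Deterministically, $O(m\log\Delta)$ time is known to suffice for $3\lceil\Delta/2\rceil$ colors, by a reduction to the bipartite case \cite{KS,COS}.

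We also work in Linial's \LOCAL{} model \cite{Lin}. Here the vertices of $G$ are processors with distinct $O(\log n)$-bit identifiers. In each round they compute without restriction and exchange messages of any length with their neighbors, and the cost is the number of rounds. A randomized algorithm must succeed with probability $1-1/\poly(n)$. Table~\ref{table:dist} lists the results closest to ours.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Reference & Number of Colors & Rounds\\
\hline
\cite{GKMU}$^\dagger$ & $\Sha$ & $\poly(\Delta,\log n)$\\
\cite{Dha} & $\Sha$ & $\tilde O(\Delta^{84}\log^5n)$\\
\cite{Dha}$^\star$ & $\Sha$ & $O(\Delta^{36}\log^2n)$\\
\cite{BMNSU}$^\dagger$ & $3\Delta/2$ & $O(\Delta^2\log n)$\\
\cite{MNS}$^\dagger$ & $(3/2+\eps)\Delta$ & $O((\eps^{-1}\log^2\Delta+\eps^{-2})\log n)$\\
\hline
Theorem~\ref{thm:main} & $\Sha$ & $O(\log n)$\\
Theorem~\ref{thm:main}$^\star$ & $\Sha$ & $O(\log\log n)$\\
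\hline
\end{tabular}
\caption{Distributed algorithms near Shannon's bound ($\star$: randomized; $\dagger$: stated for simple graphs).}
\label{table:dist}
\end{table}

Our main result removes the dependence on $\Delta$ in all of these settings.

\begin{theorem}[Algorithms for Shannon's theorem]\label{thm:main}
Let $G$ be a multigraph with $n$ vertices, $m$ edges and arbitrary maximum degree $\Delta$. A proper $\Sha$-edge-coloring of $G$ can be found
\begin{enumerate}
\item\label{it:seq} by a deterministic sequential algorithm in $O(n+m)$ time;
\item\label{it:det} by a deterministic \LOCAL{} algorithm in $O(\log n)$ rounds;
\item\label{it:rand} by a randomized \LOCAL{} algorithm in $O(\log\log n)$ rounds;
\item\label{it:star} in $O(\log^*n)$ rounds, deterministically if $\Delta\geq n^\gamma$ for a fixed $\gamma>0$, and with randomization if $\Delta\geq C\log n$ for a suitable constant $C$.
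\end{enumerate}
The implied constants in \eqref{it:seq}--\eqref{it:rand} are absolute.
\end{theorem}

For large $\Delta$, Theorem~\ref{thm:main} follows from a stronger statement, in which the number of colors adapts to the input.

\begin{theorem}[Algorithms with nearly the fewest colors]\label{thm:opt}
For each $\eps>0$ there is $\Delta_0$ such that, for multigraphs $G$ of maximum degree $\Delta\geq\Delta_0$, statements \eqref{it:seq}--\eqref{it:star} of Theorem~\ref{thm:main} hold with
\[\max\{\chi'(G),\,\lfloor(1+\eps)\Delta\rfloor\}\]
colors in place of $\Sha$. The constants now depend on $\eps$.
\end{theorem}

The algorithms are not given $\chi'(G)$, and their output is an optimal coloring whenever $\chi'(G)\geq(1+\eps)\Delta$. In particular, for large $\Delta$ they attain Vizing's bound $\Delta+\mu$ \cite{Viz} whenever the maximum multiplicity $\mu$ is at least $\eps\Delta$. Colorings of this quality were known to be computable in polynomial time \cite{SS,Jing}. Randomized linear time algorithms with $(1+\eps)\Delta$ colors were known for simple graphs \cite{Ass,BD}.

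We outline the proofs below. In \S\ref{sec:prelim} we fix conventions and prove two rounding lemmas. The three steps of the main algorithm occupy \S\ref{sec:crude}--\S\ref{sec:pieces}. We prove Theorem~\ref{thm:opt} in \S\ref{sec:opt} and Theorem~\ref{thm:main} in \S\ref{sec:main}.

\subsection{Proof Overview}

A single algorithm serves both models. Its only global steps are a coloring with $O(\Delta)$ colors and a constant number of roughly balanced orientations. Both can be computed in time independent of $\Delta$ per edge, or in a number of rounds independent of $\Delta$.

\paragraph{Splitting into pieces.}
The usual way to reduce the degree is to halve it about $\log\Delta$ times, which we cannot afford. Instead, we start from a coloring with $O(\Delta)$ colors and group its colors into blocks of constant size. The edges at a vertex may be spread unevenly over the blocks. We correct this by sending the edges of each block along the links of an expander. Each vertex bans the few links that would overload it. The outcome is $\Theta(\Delta)$ pieces of bounded degree, each with at most roughly its fair share of every degree and every multiplicity.

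\paragraph{Coloring the pieces.}
Each piece gets its own palette, slightly larger than its degree and density. Following the approach of Sanders and Steurer \cite{SS}, a bounded number of alternating path swaps suffices to remove most of the uncolored edges at a given vertex. The difficulty is that these paths are long and interfere with one another. We do not try to succeed everywhere in every piece. It is enough that each vertex of $G$ succeeds in \emph{most} of its pieces, and balanced orientations let us settle conflicts fairly in this sense. Long paths are cut by giving up a few edges, as in \cite{DHZ,SV}. It is essential that the fraction of swaps that survive the conflicts does not depend on how sparsely we cut.

\paragraph{Dense sets.}
These steps lose a factor $1+\eps$, which is too much when $\chi'(G)$ is close to $\Sha$. However, a density above $(1+\eps)\Delta$ is always caused by sets of bounded size. We contract a canonical family of such sets, color the rest with room to spare, and then color each contracted set optimally. Contracting dense odd sets is a classical device; see, e.g., \cite{Sey}.

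\paragraph{Optimality.}
Writing down a coloring takes $\Omega(m)$ time. Chang, He, Li, Pettie and Uitto \cite{CHLPU} proved that $(2\Delta-2)$-edge-coloring requires $\Omega(\log_\Delta n)$ deterministic and $\Omega(\log_\Delta\log n)$ randomized rounds. Since $\Sha\leq2\Delta-2$ for $\Delta\geq3$, parts \eqref{it:det} and \eqref{it:rand} of Theorem~\ref{thm:main} are tight for every fixed $\Delta\geq3$. Part \eqref{it:star} matches these lower bounds up to $O(\log^*n)$ when $\Delta$ is large. For intermediate $\Delta$ a gap of a factor $\log\Delta$ remains, and we have not been able to close it. Our constants are very large, and we have made no attempt to reduce them.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Conventions}

Sequential algorithms run on a word RAM with words of $\Theta(\log(n+m))$ bits, and the input lists parallel edges individually. We delete isolated vertices, so $n\leq2m$. Records with $O(\log m)$-bit keys are grouped by radix sort in linear time. In the \LOCAL{} model the vertices know $n$ and $\Delta$; randomized algorithms may draw the identifiers at random. Until the end of \S\ref{sec:pieces}, $\Delta\geq1$ is a given integer \emph{upper bound} on $\Delta(G)$.

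We often work with \emphd{auxiliary} multigraphs. Each vertex of such a multigraph has a \emphd{host} in $V(G)$, and the hosts of adjacent vertices are at distance $O(1)$ in $G$. Thus one round on it can be simulated by $O(1)$ rounds on $G$. All our auxiliary multigraphs have size $O(m)$. On those of bounded degree we freely use maximal independent sets, maximal matchings, and greedy vertex- and edge-colorings. These take linear time, or $O(\log^*n)$ rounds \cite{Lin,PR}. Each component will have only $O(1)$ vertices per host, so $O(\log n)$-bit identifiers suffice however large $\Delta$ is.

\subsection{Balanced orientations}

\begin{definition}
Let $D$ be a multigraph on $V(G)$ whose edges join vertices at distance $O(1)$ in $G$. Loops are allowed in $D$ and count twice towards the degree. For $\sigma\geq1$, a \emphd{$\sigma$-orientation} of $D$ is an orientation in which every vertex $v$ has in-degree and out-degree at least $\deg_D(v)/3-\sigma$.
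\end{definition}

\begin{lemma}\label{lem:orient}
A $\sigma$-orientation can be found
\begin{enumerate}[label=\textup{(\alph*)}]
\item with $\sigma=1$, deterministically in linear time;
\item with $\sigma=1$, in $O(\log n)$ deterministic or $O(\log\log n)$ randomized rounds;
\item with $\sigma=O(\log n)$, in $O(1)$ randomized rounds;
\item with $\sigma=O(n^\gamma)$ for any fixed $\gamma>0$, in $O(1)$ deterministic rounds.
\end{enumerate}
\end{lemma}

\begin{proof}
Loops, and pairs of parallel edges oriented oppositely, are perfectly balanced. So we may assume that $D$ is simple. For (a), use Euler tours. Part (b) is the directed degree splitting theorem of Ghaffari, Hirvonen, Kuhn, Maus, Suomela and Uitto \cite{GHKMSU}; in this form it is \cite[Corollary 1.2]{BKP} with $\eps=1/3$. For (c), orient uniformly at random. By Hoeffding's inequality, a vertex of degree $d$ fails with probability at most $2\exp(-2(d/6+\sigma)^2/d)\leq2\exp(-4\sigma/3)$.

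For (d) we concatenate trails as in \cite{GHKMSU}, matching digits as in Wagner's birthday algorithm \cite{Wag}. Write the identifiers with $T=O(1/\gamma)$ digits in base $q=\lceil n^\gamma\rceil$. Before step $j$, the unoriented edges are partitioned into trails of length at most $2^{j-1}$, and the two ends of each trail agree in their first $j-1$ digits. Initially the trails are single edges.

In step $j$, orient each closed trail consistently and drop it. Give every other trail to its end with the smaller identifier. Each vertex pairs up its trails so that the far ends in a pair have the same $j$-th digit, and concatenates each pair. It hands the at most $q$ unpaired trails to their far ends. Each vertex orients half of the trails handed to it (rounded down) towards itself and the rest away from itself, and these trails are dropped. After step $T$ all remaining trails are closed, and we orient them consistently. Each step changes the difference between the in- and out-degree of a vertex by at most $q+1$, and the whole process takes $O(2^T)$ rounds.
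\end{proof}

\begin{definition}
An algorithm is \emphd{efficient} if it has both of the following implementations:
\begin{itemize}
\item a deterministic sequential one that takes $O(m+\Delta)$ time, with $\sigma=1$;
\item for each $\sigma\geq1$, a \LOCAL{} one that consists of $O(\log^*n)$ deterministic rounds and $O(1)$ calls to a procedure for $\sigma$-orientations.
\end{itemize}
\end{definition}

Implied constants may depend on fixed parameters such as $\eps$, but never on $n$, $m$, $\Delta$ or $\sigma$.

\subsection{Thinning and cutting}

Orientations enter our algorithm only through the next two lemmas.

\begin{lemma}[Thinning]\label{lem:thin}
Let $X$ be an auxiliary graph whose maximum degree is at most a constant $d$. We can efficiently find an independent set $I$ in $X$ such that every $v\in V(G)$ that hosts $a$ vertices of $X$ hosts at least $9^{-d}a-2\sigma$ vertices of $I$.
\end{lemma}

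\begin{proof}
Partition $E(X)$ into $2d$ matchings and treat them in turn. For each edge of the current matching whose two ends still survive, join the hosts of these ends. Take a $\sigma$-orientation of the resulting multigraph, and for each edge delete from $X$ the end that corresponds to the head. A host with $a'$ survivors keeps at least $a'/3-\sigma$ of them. The bound follows by iterating $2d$ times, and no edge of $X$ keeps both ends.
\end{proof}

\begin{lemma}[Cutting]\label{lem:cut}
Fix $\xi>0$. Let $F$ be an auxiliary multigraph of maximum degree at most $2$ in which every $v\in V(G)$ hosts at most $N$ vertices. We can efficiently delete edges from $F$ so that all components have $O_\xi(1)$ vertices and every $v$ hosts at most $\xi N+6\sigma$ ends of deleted edges.
\end{lemma}

\begin{proof}
Choose $j$ with $2(2/3)^j\leq\xi$ and let $\ell=2\cdot4^j$. Take a maximal family of vertex-disjoint $\ell$-vertex paths in $F$. By maximality, every path with $3\ell$ vertices contains a member of the family. So it suffices to delete one edge from each member.

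In each member choose $4^j$ vertex-disjoint \emph{candidate} edges, and name the ends of each candidate \emph{first} and \emph{second}. Repeat the following $j$ times. Pair up the surviving candidates within each member, and for each pair join the hosts of the two first ends. Take a $\sigma$-orientation and keep from each pair the candidate that corresponds to the tail. A vertex hosting $a$ first ends keeps at most $2a/3+\sigma$ of them, so in the end it hosts at most $(2/3)^jN+3\sigma$. Now do the same $j$ times with the second ends. One candidate survives in each member, and we delete it.
\end{proof}

\section{Coloring with $O(\Delta)$ Colors}\label{sec:crude}

We need a crude coloring twice: as a starting point, and to color leftover edges.

\begin{proposition}\label{prop:crude}
There is an absolute integer constant $C_0$ such that a proper $C_0\Delta$-edge-coloring of $G$ can be found deterministically in $O(m)$ time, and also in $O(\log^*n)$ rounds.
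\end{proposition}

\subsection{Sequential Algorithm}

We may assume that $m$ is large and that $\Delta=\Delta(G)$. Let $L=\lceil\log_2m\rceil+2$, and name the vertices by binary strings of length $L-1$.

\paragraph{Small degrees.}
Suppose first that $\Delta\leq L^{O(1)}$, and let $w=\lfloor L/4\rfloor$. If $\Delta\leq w$, color greedily with $2\Delta$ colors. The colors used at a vertex are stored as a string of $2w$ bits, and a table with $2^{2w}=O(\sqrt m)$ entries finds a free color in constant time.

If $\Delta>w$, split each vertex into at most $\lceil\Delta/w\rceil\leq2\Delta/w$ vertices of degree at most $w$, and color the result with $2w$ colors. This divides $G$ into $2w$ subgraphs of maximum degree at most $2\Delta/w$. Color their disjoint union recursively and give each subgraph its own palette. There are $O(1)$ levels of recursion, each taking $O(m)$ time and losing a factor $4$ in the number of colors.

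\paragraph{Large degrees.}
Let $s=L^3$ and $d=L^{c_0}$, where $c_0$ is a large absolute constant. We may now assume $\Delta\geq d^2s$. Let $p$ be the largest power of two with $\Delta/p\geq d^2s$. It suffices to divide $G$ into $p$ subgraphs of maximum degree at most $20\Delta/p$, since the previous case applies to their disjoint union. Vertices of degree less than $d$ meet this bound automatically; call the other vertices \emph{large}. We first compress the problem.

\begin{lemma}\label{lem:bundle}
In $O(m)$ time we can partition $E(G)$ into \emphd{bundles} of maximum degree at most $2d$ so that there are only $O(L^2m/d)$ pairs consisting of a large vertex and a bundle incident to it.
\end{lemma}

\begin{proof}
As long as possible, remove a bundle of exactly $d$ parallel edges. These bundles contribute at most $2m/d$ pairs. Direct each remaining edge from its smaller to its larger end. For an edge from $u$ to $v$, let $I$ be the shortest prefix of $u$ such that at most $d$ edges go to $v$ from vertices with prefix $I$. Let $J$ be the shortest prefix of $v$ such that at most $d$ edges go from $u$ to vertices with prefix $J$. Both exist because all multiplicities are now less than $d$. Edges with the same pair $(I,J)$ form a bundle. Within a bundle, all in-degrees and out-degrees are at most $d$.

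Consider the edges directed to a vertex $v$. Call a string \emph{crowded} if it is a prefix of the tails of more than $d$ of these edges. There are at most $\deg_G(v)/d$ crowded strings of each length. Every nonempty value of $I$ extends a crowded string by one bit, so $I$ takes at most $1+2L\deg_G(v)/d$ values on these edges. As $J$ is a prefix of $v$, it takes at most $L$ values. The edges directed from $v$ are symmetric. Hence a large vertex $v$ meets $O(L^2\deg_G(v)/d)$ of these bundles.

After sorting the adjacency lists, we find the prefixes top-down, with one binary search per crowded string. This takes $O(m+L^2m/d)=O(m)$ time. One more sort forms the bundles.
\end{proof}

For a large vertex $v$ and $a\in[2d]$, let the \emph{row} $(v,a)$ be the set of bundles in which $v$ has degree exactly $a$. The rows have total size $O(L^2m/d)$. Bundles that lie in no row may be placed anywhere.

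We divide the other bundles into two sides as follows. Chop each row into chunks of size $s$ and at most one smaller chunk. If the sides are chosen uniformly at random, a chunk has more than $s/2+s/L$ bundles on one side with probability at most $2\exp(-2L)$, by Hoeffding's inequality. There are at most $2m\leq2^{L-1}$ chunks, so the expected number of such chunks is less than $1$. The method of conditional expectations (see \cite{Rag}) therefore finds a division with none. All conditional probabilities are multiples of $2^{-s}$ and can be computed exactly. The time is $L^{O(1)}$ per row entry, with an exponent independent of $c_0$.

A row of size $r$ has at most $(1/2+1/L)r+s$ bundles on each side. Recurse on both sides to depth $\log_2p\leq L$. The total time is $L^{O(1)}m/d$, which is $O(m)$ if $c_0$ is large. In each of the $p$ final parts, a row of size $r$ has at most $(1+2/L)^Lr/p+4s\leq8r/p+4s$ bundles. So if $r_a$ is the size of the row $(v,a)$, then the degree of $v$ in each part is at most
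\[\sum_{a=1}^{2d}a\left(\frac{8r_a}{p}+4s\right)\leq\frac{8\Delta}{p}+12d^2s\leq\frac{20\Delta}{p}.\]
This proves the sequential half of Proposition~\ref{prop:crude}.

\subsection{Distributed Algorithm}

We use color reduction in the style of Linial \cite{Lin}, with a lossless expander \cite{CRVW} in place of a cover-free family. (Such expanders are applied to distributed vertex coloring in \cite{FK}.)

\begin{lemma}\label{lem:reduce}
For an integer $a\geq1$, a proper $a\Delta$-edge-coloring $\phi$ can be turned in $O(1)$ rounds into a proper coloring with at most $64(\log_2a+6)\Delta$ colors.
\end{lemma}

\begin{proof}
Let $K\leq\log_2a+6$ be the least multiple of $3$ with $2^K\geq8a$. We claim that there are $K$-element sets $P_\alpha\subseteq[K]\times[64\Delta]$, one for each old color $\alpha$, such that any $s\leq\Delta$ of them have a union of size at least $2Ks/3$.

Let each $P_\alpha$ contain, for every first coordinate, one independent uniformly random element. Fix $s$ colors and expose their $Ks$ elements in order. Each repeats an earlier one with conditional probability at most $s/(64\Delta)$. So the probability of at least $Ks/3$ repetitions is at most
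\[2^{Ks}\left(\frac{s}{64\Delta}\right)^{Ks/3}\leq2^{-Ks}\left(\frac s\Delta\right)^s.\]
There are at most $(3a\Delta/s)^s$ ways to choose the colors, and $\sum_{s\geq1}(3a2^{-K})^s<1$. This proves the claim. All vertices find the same such family by exhaustive search.

By Hall's theorem, each vertex $v$ can choose pairwise disjoint sets $P_{v,e}\subseteq P_{\phi(e)}$ of size $2K/3$ for its incident edges $e$. For an edge $e$ between $u$ and $v$, the sets $P_{u,e}$ and $P_{v,e}$ lie in a common $K$-element set, so they intersect. Give $e$ the least color in their intersection. The new coloring is proper by the disjointness at each vertex.
\end{proof}

Start by coloring each edge with the identifiers of its ends and its index among the edges joining them. Then $a=\poly(n)$, and $O(\log^*n)$ applications of Lemma~\ref{lem:reduce} make $a$ an absolute constant. This completes the proof of Proposition~\ref{prop:crude}.

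\section{Splitting into Pieces of Bounded Degree}\label{sec:split}

By a \emphd{clique} we mean either the set of all edges at a vertex or the set of all edges between two given vertices. A clique has at most $\Delta$ edges.

\begin{proposition}\label{prop:split}
Fix $\eta\in(0,1)$, and let $B$ be a constant that is sufficiently large in terms of $\eta$. If $\Delta\geq B$, we can efficiently decompose $G$ into edge-disjoint subgraphs $W,G_1,\ldots,G_p$ such that $b=\Delta/p$ lies in $[B,4B]$, $\Delta(W)\leq\eta\Delta+O(\sigma)$, and
\[|X\cap E(G_j)|\leq|X|/p+\eta b\qquad\text{for every clique $X$ and every $j\in[p]$.}\]
\end{proposition}

Let $p$ be the largest perfect square not exceeding $\Delta/B$, so that $B\leq b\leq4B$. Put $\theta=\eta/6$ and $\kappa=\theta/(2C_0)$, and fix $\lambda>0$ with
\begin{equation}\label{eq:lambda}
\lambda\bigl(1+\sqrt{2C_0}/\theta\bigr)\leq\kappa.
\end{equation}
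Color $G$ by Proposition~\ref{prop:crude} and divide the colors into $p$ \emphd{blocks} of at most $2C_0b$ colors each. An edge belongs to the block of its color.

For every square $p$, Gabber and Galil \cite{GG} give an explicit $8$-regular multigraph on $p$ vertices whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value; see \cite[\S8]{HLW}. A fixed power of its adjacency matrix is a symmetric nonnegative integer matrix $A$, with row sums $K=K(\lambda)$, such that $\|Ay\|_2\leq\lambda K\|y\|_2$ for all $y$ orthogonal to the all-ones vector $\mathbf1$. Join block $i$ to piece $j$ by $A_{ij}$ \emphd{links}. For a clique $X$, let $w_X(i)\leq2C_0b$ be the number of its edges in block $i$. Give every link at block $i$ the \emphd{$X$-weight} $w_X(i)/K$.

\begin{lemma}\label{lem:ban}
Each clique $X$ can ban at most $\kappa K$ links at each block so that, at every piece, the links not banned by $X$ have total $X$-weight at most $|X|/p+\theta b$. The bans can be found in $O(|X|)$ time.
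\end{lemma}

\begin{proof}
The total weights at the pieces form the vector $Aw_X/K$, and
\[\bigl\|Aw_X/K-(|X|/p)\mathbf1\bigr\|_2^2\leq\lambda^2\|w_X\|_2^2\leq\lambda^2\cdot2C_0b\cdot\Delta=2C_0\lambda^2b^2p.\]
So the set $Z$ of pieces with total weight above $|X|/p+\theta b$ satisfies $|Z|/p\leq2C_0\lambda^2/\theta^2$.

Consider the bipartite multigraph formed by the links between $Z$ and the blocks that meet $X$. Repeatedly delete a node that has at most $\kappa K$ remaining links; if this node is a block, ban those links. Suppose the process stops early, with nonempty sets $U$ of blocks and $Z'$ of pieces remaining. Then $U$ and $Z'$ are joined by more than $\kappa K\max\{|U|,|Z'|\}\geq\kappa K\sqrt{|U||Z'|}$ links. By the expander mixing lemma, they are joined by at most
\[\frac{K|U||Z'|}{p}+\lambda K\sqrt{|U||Z'|}\leq K\sqrt{|U||Z'|}\,\bigl(\sqrt{|Z|/p}+\lambda\bigr)\]
links. This contradicts \eqref{eq:lambda}. So all nodes are deleted, and each piece in $Z$ is left with at most $\kappa K$ unbanned links of positive weight. Their total weight is at most $2C_0\kappa b=\theta b$. Only the $O(|X|)$ links at blocks meeting $X$ are ever examined.
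\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Apply Lemma~\ref{lem:ban} to every nonempty clique; in the \LOCAL{} model a single vertex sees the whole clique and does this. Every edge lies in at most three cliques. Its \emph{list} consists of the links at its block that none of these cliques banned, and has size at least $(1-3\kappa)K$.

The edges with a given block and a given list form a multigraph of maximum degree at most $8C_0B$. Color its vertices properly with $8C_0B+1$ colors, and classify its edges by the first binary digit in which the colors of their ends differ. This gives $h=O(\log B)$ bipartite multigraphs, which we call \emph{groups}. Each block has at most $2^Kh$ groups.

We halve all groups simultaneously. In each group, pair up the edges at each vertex, leaving at most one unpaired. Do this so that, as far as possible, parallel edges are paired with each other at both ends. Split each vertex into its pairs and its unpaired edge. The result is an auxiliary bipartite multigraph of maximum degree at most $2$, with at most $\Delta$ vertices per host. Apply Lemma~\ref{lem:cut} to it, move the deleted edges to $W$, and properly $2$-color the edges of each remaining component. A clique with $r$ edges in a group has at most $\lceil r/2\rceil$ edges in each half.

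Let $J$ be the least power of two with $J\geq K/\theta$. After $\log_2J$ rounds of halving, each group is divided into $J$ parts, and a clique with $r$ edges in the group has at most $r/J+1$ edges in each part. Taking $\xi=\eta/\log_2J$ in Lemma~\ref{lem:cut} gives $\Delta(W)\leq\eta\Delta+O(\sigma)$.

Distribute the $J$ parts of each group as evenly as possible among the links of its list, and let $G_j$ consist of the edges given to the links at piece $j$. Since $3\kappa\leq3\theta/2$ and $\theta\leq1/6$, a link receives at most
\[\frac{J}{(1-3\kappa)K}+1\leq\frac{(1+3\theta)J}{K}\]
parts of any group. Hence a link at block $i$ receives at most $(1+3\theta)w_X(i)/K+2^KhJ$ edges of a clique $X$, and none if $X$ banned it. Summing over the $K$ links at piece $j$ and using $|X|/p\leq b$, we get
\[|X\cap E(G_j)|\leq(1+3\theta)\bigl(|X|/p+\theta b\bigr)+K2^KhJ\leq|X|/p+5\theta b+K2^KhJ.\]
The constants $K$ and $J$ do not depend on $B$, and $h=O(\log B)$. So the last term is at most $\theta b$ when $B$ is large.
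\end{proof}

\section{Coloring the Pieces}\label{sec:pieces}

The main result of this section is the following.

\begin{proposition}\label{prop:pieces}
Fix integers $k\geq1$ and $t\geq3$. Let $G_1,\ldots,G_p$ be edge-disjoint subgraphs of $G$ such that in each of them
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{h:deg} the maximum degree is less than $(1-1/t)k$, and
\item\label{h:den} every set $S$ of fewer than $t$ vertices spans at most $k\lfloor|S|/2\rfloor$ edges.
\end{enumerate}
Then we can efficiently find a proper partial $k$-edge-coloring of each $G_j$ so that the uncolored edges together form a subgraph of $G$ of maximum degree at most $(t^2+1)p+O(\sigma)$.
\end{proposition}

Let $H$ be the disjoint union of the $G_j$, without isolated vertices. It is an auxiliary multigraph with at most $p$ vertices per host. At any time, each edge of $H$ is \emphd{colored}, \emphd{blank} or \emphd{discarded}, and the colored edges are properly colored. Initially all edges are blank. Discarded edges are never used again.

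Let $M(x)\subseteq[k]$ be the set of colors missing at $x\in V(H)$. By \ref{h:deg} we always have $|M(x)|>k/t$, so
\begin{equation}\label{eq:pigeon}
\text{among any $t$ vertices of $H$, some two have a common missing color.}
\end{equation}

\subsection{Augmenting many trees at once}

A \emphd{target} is a rooted tree of blank edges with at most $t$ vertices, two of which have a common missing color. Its host is the host of its root.

\begin{lemma}\label{lem:trees}
There is $c=c(k,t)>0$ such that the following holds for every fixed $\xi>0$. Given vertex-disjoint targets, we can efficiently modify the coloring and declare some of the targets \emphd{successful} so that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item one edge of each successful target becomes colored, and the set of blank edges is otherwise unchanged;
\item a vertex of $G$ that hosts $a$ targets hosts at least $ca-O(\sigma)$ successful ones;
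\item every vertex of $G$ hosts at most $\xi p+O(\sigma)$ ends of newly discarded edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Initially all targets are \emph{live}. Each live target maintains a path $x_0x_1\ldots x_r$ in its tree, with $1\leq r<t$, and a color $\alpha\in M(x_0)\cap M(x_r)$. We run $t$ phases. In each phase, every target with $r\geq2$ that stays live shortens its path.

At the start of a phase, each live target with $r\geq2$ chooses a color $\beta\in M(x_1)$. If $\beta=\alpha$, it replaces its path by $x_0x_1$. Otherwise it \emph{requests} the pair $\{\alpha,\beta\}$. We then go through all pairs of colors in turn, and perform three steps for each.

\emph{Step 1.} Apply Lemma~\ref{lem:cut}, with parameter $\xi/(tk^2)$, to the subgraph of $H$ colored with the current pair. Discard the deleted edges. This can only enlarge the missing sets.

\emph{Step 2.} Each live target that requested the current pair finds the component $P$ of the two-colored subgraph that contains its vertex $x_1$. Since $\beta\in M(x_1)$, this is a path of bounded length with $x_1$ as an end (possibly a single vertex). If the other end of $P$ lies in a different live target, we say that these two targets \emph{conflict}. A target causes at most one conflict, and each of its vertices is the far end of at most one path $P$. So the conflict graph on all live targets has maximum degree at most $t+1$. Apply Lemma~\ref{lem:thin} to this graph. Only the targets in the independent set stay live.

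\emph{Step 3.} Each live target that requested the current pair swaps the two colors on its path $P$. These paths are distinct components, because two targets with the same path would conflict. A swap changes missing sets only at the ends of the path, so no live target is affected by the swap of another. After its own swap, a target has $\alpha\in M(x_1)$. At least one of $x_0$ and $x_r$ is not an end of $P$ and thus still misses $\alpha$. Accordingly, the target replaces its path by $x_0x_1$ or by $x_1\ldots x_r$.

After the last phase every live target has $r=1$. It colors the edge $x_0x_1$ with $\alpha$ and is declared successful. This gives (a). Lemmas~\ref{lem:thin} and~\ref{lem:cut} were each applied at most $tk^2$ times, which gives (c), and also (b) with $c=9^{-(t+1)tk^2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pieces}}

Let $u(x,y)$ be the number of blank edges between $x,y\in V(H)$. Call $x$ \emphd{bad of the first kind} if $u(x,y)>t$ for some $y$. Call it \emphd{bad of the second kind} if $u(x,y)>0$ for at least $t-1$ vertices $y$. A vertex that is not bad is incident to at most $t^2$ blank edges.

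A \emphd{move} at a bad vertex $x$ consists of preparing a target rooted at $x$ and submitting it to Lemma~\ref{lem:trees}. The preparation is as follows.

\paragraph{Moves of the second kind.} Take a star of blank edges with center $x$ and $t$ vertices. It is a target by \eqref{eq:pigeon}.

\paragraph{Moves of the first kind.} For $j\geq1$, let $S_j$ be the set of vertices reachable from $x$ along pairs $\{y,z\}$ with $u(y,z)\geq j$. If $|S_1|\geq t$, take a tree of blank edges on $t$ vertices including $x$; it is a target by \eqref{eq:pigeon}. Otherwise
\[2\leq|S_{t+1}|\leq\cdots\leq|S_1|<t,\]
so $S_j=S_{j+1}$ for some $j\in[t]$. Call this set $S$. It is spanned by a tree $T$ of blank edges all of whose pairs have $u\geq j+1$, while every pair with exactly one vertex in $S$ has $u\leq j-1$.

As $S$ spans a blank edge, \ref{h:den} shows that some color $\alpha$ appears on fewer than $\lfloor|S|/2\rfloor$ edges inside $S$. Hence two vertices of $S$ are not incident to an edge of color $\alpha$ inside $S$. Make the edges of color $\alpha$ at these two vertices blank. There are at most two such edges, they leave $S$, and they are not parallel. Now $T$ is a target.

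\medskip

We record two properties of moves.

First, a move of the first kind increases $u$ only on pairs where the new value is at most $j\leq t$, and a move of the second kind does not increase $u$ at all. This holds whether or not the move succeeds. So no vertex ever becomes bad of the first kind, and moves of the second kind create no bad vertices of either kind.

Second, let $B_x$ be the ball of radius $t$ around $x$ in $H$, and let
\[\Psi_x=\sum3^{u(y,z)},\]
where the sum is over the pairs $\{y,z\}\subseteq B_x$ that are adjacent in $H$. Then $\Psi_x\leq R$ for an integer $R=R(k,t)$. A move at $x$ changes $u$ only on pairs inside $B_x$, and \emph{a successful move strictly decreases $\Psi_x$}. This is clear if no edge is made blank. In the remaining case the preparation adds at most $2(3^j-3^{j-1})=4\cdot3^{j-1}$ to $\Psi_x$, and coloring an edge of $T$ subtracts at least $3^{j+1}-3^j=6\cdot3^{j-1}$.

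\paragraph{Sweeps.} Fix one of the two kinds, and let ``bad'' refer to it. A \emph{sweep} begins by using Lemma~\ref{lem:thin} to select bad vertices $x$ whose balls $B_x$ are pairwise disjoint. The degree of the conflict graph here is bounded in terms of $k$ and $t$. We then repeat the following $R$ times: every selected vertex that is still bad, and none of whose moves in this sweep has failed, makes a move. The targets are vertex-disjoint, so one application of Lemma~\ref{lem:trees} handles all of them.

By part (a) of that lemma, $\Psi_x$ is affected only by the moves at $x$. So a selected vertex none of whose moves fails is no longer bad at the end of the sweep. By Lemma~\ref{lem:thin} and part (b), a sweep reduces the number of bad vertices at any host from $a$ to at most $(1-c')a+O(\sigma)$. Here $c'>0$ depends only on $k$ and $t$, and \emph{not} on $\xi$.

Thus, after a number of sweeps that depends only on $k$ and $t$, every host has at most $p/(4k)+O(\sigma)$ bad vertices. We do this for the first kind and then for the second kind. The total number of applications of Lemma~\ref{lem:trees} is independent of $\xi$. We may therefore choose $\xi$ so small that every $v\in V(G)$ is incident to at most $p/2+O(\sigma)$ discarded edges. In the end, the number of blank or discarded edges at $v$ is at most
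\[t^2p+k\left(2\cdot\frac{p}{4k}+O(\sigma)\right)+\frac p2+O(\sigma)=(t^2+1)p+O(\sigma).\]
The algorithm consists of $O(1)$ applications of Lemmas~\ref{lem:thin} and~\ref{lem:cut} and $O(1)$ steps of bounded radius on the bounded degree multigraph $H$. So it is efficient. \qed

\subsection{Multigraphs of low density}

We can now give a fast algorithmic form of Kahn's asymptotic version \cite{Kahn} of Theorem~\ref{thm:gs}.

\begin{proposition}\label{prop:kahn}
Fix $\eps>0$. If $\Delta(G)\leq\Delta$ and $e(S)\leq\Delta\lfloor|S|/2\rfloor$ for all $S\subseteq V(G)$, then we can efficiently find a proper edge-coloring of $G$ with at most $(1+\eps)\Delta+O(\sigma)$ colors.
\end{proposition}

\begin{proof}
Let $t\geq3$ be a large integer, let $\eta=t^{-2}$, and let $B\geq t^4$ be large enough for Proposition~\ref{prop:split}. If $\Delta<B$, Proposition~\ref{prop:crude} suffices. Otherwise apply Proposition~\ref{prop:split} and put $k=\lceil(1+3/t)b\rceil$. Since $b\leq4B$, the number $k$ is bounded by a constant.

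Each $G_j$ has maximum degree at most $(1+t^{-2})b<(1-1/t)k$. A set $S$ with $|S|<t$ spans at most
\[\frac{e(S)}p+\eta b\binom{|S|}2\leq(1+\eta t)\,b\left\lfloor\frac{|S|}2\right\rfloor\leq k\left\lfloor\frac{|S|}2\right\rfloor\]
edges of $G_j$. So Proposition~\ref{prop:pieces} applies, and we give each $G_j$ its own palette. As $p\leq\Delta/t^4$, the uncolored edges together with $W$ have maximum degree at most
\[(t^2+1)p+\eta\Delta+O(\sigma)\leq3\Delta/t^2+O(\sigma).\]
Color them with new colors by Proposition~\ref{prop:crude}. The total number of colors is at most
\[pk+\frac{3C_0\Delta}{t^2}+O(\sigma)\leq\left(1+\frac3t+\frac1{t^4}+\frac{3C_0}{t^2}\right)\Delta+O(\sigma),\]
which is as required when $t$ is large.
\end{proof}

\section{Proof of Theorem~\ref{thm:opt}}\label{sec:opt}

From now on $\Delta=\Delta(G)\geq1$. Fix $\delta\in(0,1]$ and put $Q=(1+\delta)\Delta$. For $S\subseteq V(G)$ let
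\[f(S)=e(S)-Q(|S|-1)/2.\]
A set $S$ of odd size is \emphd{dense} if $f(R)\leq f(S)$ for every $R\subseteq S$ of odd size. Singletons are dense, and every dense set has $f(S)\geq0$. If a dense set is partitioned into a set $A$ of even size and a set $R$ of odd size, then by definition
\begin{equation}\label{eq:dense}
e(A)+e(A,R)\geq Q|A|/2.
\end{equation}
Let $G_S$ be obtained from $G$ by contracting $V(G)\setminus S$ to a single vertex $z$ and deleting loops. (If $S=V(G)$, then $z$ is isolated.)

\begin{lemma}\label{lem:dense}
Let $S$ be a dense set.
\begin{enumerate}[label=\textup{(\alph*)}]
\item At most $\Delta$ edges leave $S$, and $|S|\leq1+1/\delta$.
\item The pairs of multiplicity at least $\delta^2\Delta$ form a connected graph on $S$.
\item $\chi'(G_S)\leq\max\{\chi'(G),\Delta+1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The number of edges leaving $S$ is at most $\Delta|S|-2e(S)\leq\Delta-\delta\Delta(|S|-1)$, and it is nonnegative.

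(b) Any partition of $S$ into two nonempty sets has an even part $A$ and an odd part $R$. Combining $2e(A)+e(A,R)\leq\Delta|A|$ with \eqref{eq:dense} gives $e(A,R)\geq\delta\Delta|A|$. Since $|R|\leq1/\delta$, some pair between $A$ and $R$ has multiplicity at least $\delta^2\Delta$.

(c) By (a), $\Delta(G_S)\leq\Delta$. An odd set of vertices of $G_S$ is either a subset of $S$, or has the form $A\cup\{z\}$ with $A\subseteq S$ of even size. In the second case, let $R=S\setminus A$. By \eqref{eq:dense}, the number of edges spanned by $A\cup\{z\}$ is at most
\[\Delta|A|-e(A)-e(A,R)\leq(\Delta-Q/2)|A|\leq\Delta|A|/2.\]
Hence $\Gamma(G_S)\leq\max\{\chi'(G),\Delta\}$, and Theorem~\ref{thm:gs} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:contract}
The inclusion-maximal dense sets partition $V(G)$. Contracting each of them and deleting loops gives a multigraph $G'$ with $\Delta(G')\leq\Delta$ in which every vertex set $U$ spans at most $Q\lfloor|U|/2\rfloor$ edges.
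\end{lemma}

\begin{proof}
Let $S$ and $T$ be dense sets with $A=S\cap T\neq\varnothing$. If $|A|$ were even, then \eqref{eq:dense} for $S$ and for $T$ would give
\[\Delta|A|\geq2e(A)+e(A,S\setminus A)+e(A,T\setminus A)\geq Q|A|,\]
which is false. So $|A|$ and $|S\cup T|$ are odd. Since $f$ is supermodular and $T$ is dense,
\begin{equation}\label{eq:union}
f(S\cup T)\geq f(S)+f(T)-f(A)\geq f(S).
\end{equation}
Among the odd subsets of $S\cup T$ that maximize $f$, let $R$ be a largest one. Then $R$ is dense, and without loss of generality it meets $S$. By \eqref{eq:union} for the pair $R,S$, we have $S\subseteq R$. So $R$ meets $T$, and in the same way $T\subseteq R$. Thus $S\cup T=R$ is dense. This proves the first statement.

Lemma~\ref{lem:dense}(a) gives $\Delta(G')\leq\Delta$, which also settles the case of even $|U|$. Let $|U|$ be odd, regard $U$ as a family of maximal dense sets, and let $T$ be their union. An odd subset $R$ of $T$ that maximizes $f$ is dense, so it lies in some $S_0\in U$. As $|T|$ is odd, $f(T)\leq f(R)\leq f(S_0)\leq\sum_{S\in U}f(S)$. The number of edges of $G'$ inside $U$ is
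\[e(T)-\sum_{S\in U}e(S)=\frac{Q(|U|-1)}2+f(T)-\sum_{S\in U}f(S)\leq\frac{Q(|U|-1)}2.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:all}
There is an efficient algorithm that properly edge-colors $G$ with at most $\max\{\chi'(G),\,(1+3\delta)\Delta+O(\sigma)\}$ colors.
\end{proposition}

\begin{proof}
Find the maximal dense sets and form $G'$. Color $G'$ by Proposition~\ref{prop:kahn}, with $\lceil Q\rceil$ in place of $\Delta$ and $\delta$ in place of $\eps$. This uses $q\leq(1+3\delta)\Delta+O(\sigma)$ colors.

For each maximal dense set $S$ with $|S|>1$, find an optimal coloring of $G_S$. The edges leaving $S$ have distinct colors in this coloring, since they all meet $z$. They also have distinct colors in the coloring of $G'$. So we can permute the colors of $G_S$ within $[\max\{q,\chi'(G_S)\}]$ to make the two colorings agree on these edges. Together, the colorings give a proper coloring of $G$. Lemma~\ref{lem:dense}(c) bounds the number of colors.

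By Lemma~\ref{lem:dense}(a) and (b), dense sets have bounded diameter. So in the \LOCAL{} model they are found and colored in $O(1)$ rounds, and $G'$ can be simulated with constant overhead.

For the sequential bound, note that the pairs of multiplicity at least $\delta^2\Delta$ form a graph of maximum degree at most $\delta^{-2}$ with $O(m/\Delta)$ edges. It has $O(m/\Delta)$ connected vertex sets of size between $2$ and $1+1/\delta$, and these include all dense sets other than singletons. We may therefore spend $O(\Delta)$ time on each. This is enough to test whether it is dense and maximal. It is also enough to color $G_S$ optimally. Indeed, this is an integer program with $O(1)$ variables, one for each matching of the underlying simple graph, and with coefficients at most $\Delta$. Lenstra's algorithm \cite{Len} solves it in time polynomial in $\log\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
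We may assume $\eps\leq1$. Apply Proposition~\ref{prop:all} with $\delta=\eps/6$. There is $C'=C'(\eps)$ such that the number of colors is at most $\max\{\chi'(G),\lfloor(1+\eps)\Delta\rfloor\}$ whenever $\Delta\geq C'\sigma$. With $\Delta_0=C'$, statements \eqref{it:seq}--\eqref{it:rand} follow from Lemma~\ref{lem:orient}(a) and (b). The randomized part of \eqref{it:star} follows from Lemma~\ref{lem:orient}(c). The deterministic part follows from Lemma~\ref{lem:orient}(d) with $\gamma/2$ in place of $\gamma$ when $n$ is large, and from \eqref{it:det} when $n$ is bounded.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Apply Theorem~\ref{thm:opt} with $\eps=1/2$. As $\chi'(G)\leq\Sha$ by Theorem~\ref{thm:sha}, this proves Theorem~\ref{thm:main} for all $\Delta$ above an absolute constant $\Delta_0$. It remains to prove \eqref{it:seq}--\eqref{it:rand} for $\Delta<\Delta_0$; part \eqref{it:star} then concerns only bounded $n$ and follows from \eqref{it:det}.

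This case is a combination of known results. We follow the peeling scheme of \cite{GKMU,BMNSU} and use two tools. On multigraphs of bounded degree, each runs deterministically in linear time, and in $O(\log n)$ deterministic or $O(\log\log n)$ randomized rounds.

\begin{enumerate}[label=(T\arabic*)]
\item\label{t:half} \emph{The edges can be colored red and blue so that a vertex of degree $d$ has $\lfloor d/2\rfloor$ or $\lfloor d/2\rfloor+1$ red edges.} The distributed bounds are due to Brandt, Kuhn and Parsaeian \cite[Theorem 1.1]{BKP}. Sequentially, join a new vertex to all vertices of odd degree. In each component, color an Euler tour alternately, beginning with red and starting at the new vertex if it is present.
\item\label{t:brooks} \emph{A simple graph of maximum degree at most $3$ with no $K_4$ can be properly vertex-colored with $3$ colors.} This is a case of Brooks' theorem. The distributed bounds are due to Bourreau, Brandt and Nolin \cite{BBN}; for the sequential bound see \cite{BW}.
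\end{enumerate}

If $\Delta\leq2$, a greedy coloring uses $2\Delta-1=\Sha$ colors. Let $\Delta\geq3$. Since $\lfloor3(\Delta-2)/2\rfloor+3=\Sha$, it suffices by induction to find and $3$-edge-color a subgraph $H$ with $\Delta(G-E(H))\leq\Delta-2$.

Attach pendant edges so that every original vertex has degree exactly $\Delta$. We first find a subgraph in which every original vertex has degree $2$ or $3$. This is essentially \cite[Theorem 1.4]{BKP}; we give an argument that covers multigraphs and the sequential model. Let $j=\lceil\log_2\Delta\rceil$ and give every edge the weight $r=\lceil2^{j+1}/\Delta\rceil\leq2^j$. Note that $\lfloor\Delta r/2^j\rfloor=2$.

Suppose that all original vertices have weighted degree in $\{s,s+1\}$; initially this holds with $s=\Delta r$. Apply \ref{t:half} to the edges of odd weight, and halve all weights. If $s$ is even, round the red edges up and the blue edges down. If $s$ is odd, do the opposite. A weighted degree $y$ becomes $\lfloor y/2\rfloor$ or $\lfloor y/2\rfloor+1$ in the first case, and $\lceil y/2\rceil-1$ or $\lceil y/2\rceil$ in the second. In both cases the new weighted degrees lie in $\{\lfloor s/2\rfloor,\lfloor s/2\rfloor+1\}$. After $j$ such steps all weights are $0$ or $1$, and all original vertices have weighted degree $2$ or $3$.

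Let $H$ consist of the edges of $G$ of weight $1$. Then $\Delta(H)\leq3$ and $\Delta(G-E(H))\leq\Delta-2$. Remove from $H$ a maximal matching of the subgraph induced by its vertices of degree $3$. Both inequalities still hold, and now no two vertices of degree $3$ are adjacent in $H$.

It follows that every edge of $H$ is adjacent to at most three others. Moreover, no four edges of $H$ are pairwise adjacent. Such edges would either share a vertex, or form a triangle with a doubled side whose ends both have degree $3$. So \ref{t:brooks} applies to the line graph of $H$ and gives a proper $3$-edge-coloring of $H$. There are fewer than $\Delta_0$ levels of induction, each with $O(1)$ uses of \ref{t:half} and \ref{t:brooks}. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
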